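\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{hyperref}

\newcommand{\IN}{\mathbb{N}}
\newcommand{\Baire}{\IN^\IN}
\newcommand{\Cantor}{2^\IN}
\newcommand{\In}{\subseteq}
\newcommand{\mto}{\rightrightarrows}
\newcommand{\prefix}{\sqsubseteq}
\newcommand{\leqT}{\leq_{\mathrm T}}
\newcommand{\equivT}{\equiv_{\mathrm T}}
\newcommand{\leqW}{\leq_{\mathrm W}}
\newcommand{\equivW}{\equiv_{\mathrm W}}
\newcommand{\leqC}{\leq_{\mathrm W}^*}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\range}{\mathrm{range}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\TD}{\mathsf{TD}}
\newcommand{\sTD}{\mathsf{sTD}}
\newcommand{\DIS}{\mathsf{DIS}}
\newcommand{\NON}{\mathsf{NON}}
\newcommand{\UB}{\mathsf{UB}}
\newcommand{\U}{\mathsf{U}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
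\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\title[Strong Turing Determinacy]{Strong Turing Determinacy Implies\\ the Axiom of Determinacy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brattka asked whether the axiom of determinacy $\AD$ must hold if the discontinuity problem is the weakest discontinuous problem in the continuous Weihrauch lattice. We trace this question back to a question on the Turing degrees, which we then settle. \emph{Strong Turing determinacy} is the principle, going back to Martin, that every Turing cofinal set of reals contains a pointed perfect set. We prove in $\ZF$ that it is equivalent to $\AD$. By work of Woodin, this principle was known to yield determinacy for Suslin sets and for the sets in $L(\mathbb R)$, given dependent choice. Our proof treats all games at once and uses neither scales nor inner models. It turns a non-determined game into a rule that decides infinitely many knockout tournaments simultaneously, and it uses the winners to build a cofinal set without a pointed perfect subset. It follows that, over $\ZF+\DC$, the axiom $\AD$ is equivalent to the non-existence of a Bernstein set for pointed perfect sets. It is also equivalent to Weihrauch determinacy, even when the latter is restricted to total parallelizable problems and stripped of all uniformity.
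\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Weihrauch complexity compares mathematical problems by the possibility of solving one with the help of another (see \cite{BGP21} for a survey). The shape of the resulting lattice immediately above the continuous problems depends on set theory. In this article we determine which axiom is responsible for the simple picture found by Brattka~\cite{Bra23}. Our base theory is $\ZF$, and every use of dependent choice $\DC$ is indicated.

As in \cite{Bra23}, a \emph{problem} is a multi-valued function $f:\In\Baire\mto\Baire$ that admits a \emph{realizer}, that is, a function $F$ with $F(p)\in f(p)$ for all $p\in\dom(f)$. Problems on other represented spaces can be replaced by their versions on names. A problem is \emph{continuous} if some realizer of it is continuous. We write $f\leqW g$ if there are computable $H,K$ such that $p\mapsto H\langle p,GK(p)\rangle$ realizes $f$ for every realizer $G$ of $g$. We write $f\leqC g$ if this holds with continuous $H,K$.

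Let $\Phi$ be the standard representation of the continuous partial functions on Baire space. Every such function has an extension $\Phi_q$ with $q\in\Baire$, and $\U\langle q,p\rangle:=\Phi_q(p)$ is computable. The \emph{discontinuity problem} $\DIS$ asks, given $p\in\Baire$, for some $q\in\Baire$ with $q\neq\U(p)$.

\begin{definition}[Weihrauch determinacy]
A problem $f$ is \emph{effectively discontinuous} if there is a continuous $D:\Baire\to\dom(f)$ such that, for all $q$, the value $\Phi_qD(q)$ is undefined or lies outside $fD(q)$. \emph{Weihrauch determinacy} is the statement that every discontinuous problem is effectively discontinuous.
\end{definition}

These notions were introduced in response to Schr\"oder's question whether there is a least discontinuous problem with respect to $\leqC$. The following was proved in \cite{Bra23}, with the help of games of Nobrega and Pauly~\cite{NP19}.

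\begin{theorem}[Brattka]
\label{thm:Brattka}
In $\ZF+\DC$ the following hold:
\begin{enumerate}
\item A problem $f$ is effectively discontinuous if and only if $\DIS\leqC f$.
\item $\AD$ implies Weihrauch determinacy.
\end{enumerate}
\end{theorem}

\begin{question}[Brattka]
\label{quest:Brattka}
Is the converse of Theorem~\ref{thm:Brattka}~(2) provable in $\ZF+\DC$?
\end{question}

The same article shows that under the axiom of choice Weihrauch determinacy fails even for total parallelizable problems. One can therefore sharpen the question and ask whether this restricted dichotomy already implies $\AD$. We will see that the sharper question leads to the following well-known principles.

A set $A\In\Baire$ is \emph{cofinal} if every $p\in\Baire$ is Turing reducible to a member of $A$. A perfect binary tree $T$ is \emph{pointed} if each of its infinite branches computes $T$. The set $[T]$ of these branches is then a \emph{pointed perfect set}.

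\begin{definition}[Turing determinacy]
\emph{Turing determinacy} $\TD$ states that every set of Turing degrees contains a cone or is disjoint from a cone. \emph{Strong Turing determinacy} $\sTD$ states that every cofinal $A\In\Cantor$ contains a pointed perfect set.
\end{definition}

Martin's argument~\cite{Mar68} shows that $\AD$ implies $\sTD$ (see also \cite{MSS16}). In turn $\sTD$ implies $\TD$, because a pointed perfect set meets every degree above its tree. Whether these implications can be reversed is an old problem, and the prevailing conjecture is that both can~\cite{Woo21}. Harrington's work~\cite{Har78} gives a reversal for analytic sets, by way of sharps. Woodin proved that over $\ZF+\DC$ the principle $\TD$ implies $\AD$ in $L(\mathbb R)$ and the determinacy of all Suslin sets (see \cite{Woo21,PWY23}). For arbitrary sets, individual consequences of $\AD$ have been recovered. Sami~\cite{Sam89} derived the continuum hypothesis from $\TD$, and Peng and Yu~\cite{PY21} derived countable choice for reals. Peng, Wu and Yu~\cite{PWY23} give proofs of the classical regularity properties from $\sTD$, which they attribute to Woodin.

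Our main result recovers $\AD$ itself from $\sTD$, with no choice principle and no assumption on the shape of the universe (see section~\ref{sec:main}).

\begin{theorem}[Strong Turing determinacy]
\label{thm:main}
In $\ZF$, the principles $\sTD$ and $\AD$ are equivalent.
\end{theorem}

This yields a positive answer to Question~\ref{quest:Brattka} and to its sharper form. It also yields a description of $\AD$ that mentions no games (see Theorems~\ref{thm:Bernstein} and~\ref{thm:Weihrauch}, and Figure~\ref{fig:determinacy}).

\begin{theorem}[Characterizations of determinacy]
In $\ZF+\DC$, each of the following is equivalent to $\AD$:
\begin{enumerate}
\item Weihrauch determinacy.
\item Weihrauch determinacy for total parallelizable problems.
\item For every $B\In\Cantor$, one of $B$ and $\Cantor\setminus B$ contains a pointed perfect set.
\end{enumerate}
\end{theorem}

\begin{figure}[htb]
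\begin{tikzpicture}
\node (AD) at (0,1.6) {$\AD$};
\node (W) at (5.2,1.6) {Weihrauch determinacy};
\node[align=center] (P) at (5.2,0) {Weihrauch determinacy for\\ total parallelizable problems};
\node (S) at (0,0) {$\sTD$};
\node (T) at (-2.5,0) {$\TD$};
\draw[thick,->] (AD) -- (W);
\draw[thick,->] (W) -- (P);
\draw[thick,->] (P) -- (S);
\draw[thick,->] (S) -- node[left] {Theorem~\ref{thm:main}} (AD);
\draw[thick,->] (S) -- (T);
\end{tikzpicture}
\caption{A cycle of implications over $\ZF+\DC$.}
\label{fig:determinacy}
\end{figure}

The proof of Theorem~\ref{thm:main} starts from $\sTD$ and a non-determined game, and it has three steps. First, we show that \emph{each} player can play this game on countably many boards so as to win on at least one of them. Second, we let these two strategies compete. Suppose that infinite teams are entered in knockout tournaments of bounded finite size. The strategies then select winners in such a way that every team has one. Third, we take the teams from the pointed perfect sets and delete all winners. If the tournaments are large enough, the deleted points have small measure in every fiber of $\Baire\times\Cantor$. The remaining set is cofinal and has no pointed perfect subset.

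The second step is inspired by the determinacy method of Marks~\cite{Mar16}, who combines copies of a winning strategy to rule out Borel selections of a closely related kind. We use this connection in the opposite direction.

Section~\ref{sec:pointed} brings $\sTD$ into a uniform form. Sections~\ref{sec:simultaneous}, \ref{sec:tournaments} and~\ref{sec:main} carry out the three steps. Section~\ref{sec:Weihrauch} contains the consequences for the Weihrauch lattice, and section~\ref{sec:conclusions} records what our method leaves undecided.

\section{Pointed Sets and Computable Left Inverses}
\label{sec:pointed}

We denote the prefix relation by $\prefix$, the empty word by $\varepsilon$, and the prefix of $p$ of length $n$ by $p|_n$. Juxtaposition means concatenation. Angle brackets denote the usual pairing and tupling functions on $\IN$ and $\Baire$. The map
\[\iota:\Baire\to\Cantor,\quad p\mapsto0^{p(0)}10^{p(1)}1\dots\]
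is computable and has a computable inverse on its range.

We fix a list $(h_e)_{e\in\IN}$ of all total computable monotone word functions $\IN^*\to\IN^*$. We put $\Psi_e(p):=\sup_nh_e(p|_n)$ whenever this supremum is infinite. Every computable partial function on Baire space is extended by some $\Psi_e$. In particular, $p\leqT q$ holds if and only if $p=\Psi_e(q)$ for some $e$.

\begin{definition}[Rich sets]
A set $A\In\Baire$ is \emph{rich} if there is a continuous $F:\Baire\to A$ with $p\leqT F(p)$ for all $p\in\Baire$.
\end{definition}

The results of this section are variants of standard facts on uniformly pointed trees (compare \cite{MSS16}). We include proofs in order to have the exact form that we need, and to make visible that no choice is involved.

\begin{lemma}[Uniformity]
\label{lem:uniform}
If $A\In\Baire$ is rich, then there are a continuous $E:\Baire\to A$ and an $e\in\IN$ with $\Psi_eE=\id$.
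\end{lemma}
\begin{proof}
Let $F=\Phi_q$ witness that $A$ is rich. The sets
\[X_i:=\{u\in\Cantor:\Psi_iF\langle q,u\rangle=\langle q,u\rangle\}\]
cover $\Cantor$. By the Baire category theorem, which holds for Cantor space in $\ZF$, some $X_i$ is dense in a cylinder $s\Cantor$. Let $g$ be a monotone word function, computable from $q$, that approximates $u\mapsto F\langle q,u\rangle$, and let $h:=h_ig$. Every binary word $t$ extending $s$ has the following two properties.
\begin{enumerate}
\item $h(t)\prefix\langle q,u\rangle$ for all $u\in t\Cantor$. Indeed, this is a closed condition on $u$, and it holds on the dense subset $X_i\cap t\Cantor$.
\item For every $n$ there is a binary extension $t'$ of $t$ with $|h(t')|\geq n$. Indeed, $X_i\cap t\Cantor$ is not empty.
\end{enumerate}
Given $p\in\Baire$, put $t_0:=s$. Let $t_n'$ be the first binary extension of $t_n$ with $|h(t_n')|\geq n$, and put $t_{n+1}:=t_n'0^{p(n)}1$. Then $u_p:=\sup_nt_n$ depends continuously on $p$, and so does $E(p):=F\langle q,u_p\rangle\in A$. By (1) and the choice of the $t_n'$ we have $\Psi_iE(p)=\langle q,u_p\rangle$. From this pair we can compute $h$, and then successively $t_0',p(0),t_1,t_1',p(1),\dots$. The algorithm does not depend on $p$. Hence $E$ has a computable left inverse.
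\end{proof}

\begin{lemma}[Rich and pointed sets]
\label{lem:rich}
A set $A\In\Cantor$ is rich if and only if it contains a pointed perfect set. Moreover, $\sTD$ holds if and only if every cofinal subset of $\Baire$ is rich.
\end{lemma}
\begin{proof}
Let $[T]\In A$ be pointed and perfect. Let $F(p)$ be the branch of $T$ that follows the bits of $\iota(p)$ at the successive branching nodes. Then $F$ is continuous, and $F(p)$ computes $T$ and therefore $p$.

Conversely, let $A$ be rich, and let $E=\Phi_q$ be as in Lemma~\ref{lem:uniform}. The set $\{E\langle q,u\rangle:u\in\Cantor\}\In A$ is homeomorphic to Cantor space. By compactness, its tree of prefixes is computable from $q$. Each of its members computes $q$, so the tree is pointed.

For the second statement, only one direction remains to be shown. If $A\In\Baire$ is cofinal, then so is $\iota(A)\In\Cantor$. If $F$ witnesses that $\iota(A)$ is rich, then $\iota^{-1}F$ witnesses that $A$ is rich.
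\end{proof}

\begin{proposition}[Martin]
\label{prop:Martin}
$\AD$ implies $\sTD$.
\end{proposition}
\begin{proof}
Let $A$ be cofinal. Consider the game in which player I produces $p$, player II produces $z$, and II wins if $z\in A$ and $p\leqT z$. Any strategy of I is defeated by a member of $A$ that computes it. So II has a winning strategy, and the induced map $p\mapsto z$ shows that $A$ is rich.
\end{proof}

\section{Simultaneous Games}
\label{sec:simultaneous}

We fix a Gale-Stewart game $G$ with moves in $\IN$. Player I is \emph{to move} at the words of even length, and player II at those of odd length. As in Wadge games, we will allow the players to hesitate. A player who hesitates forever loses.

\begin{definition}[Slow runs]
A \emph{slow run} is a sequence $r=(r_t)_{t\in\IN}$ of words such that $r_0=\varepsilon$ and each $r_{t+1}$ extends $r_t$ by at most one number. If $\sup_tr_t$ is infinite, then the \emph{winner} of $r$ is the winner of the run $\sup_tr_t$ in $G$. If $\sup_tr_t$ is a finite word $w$, then the winner of $r$ is the player who is not to move at $w$.
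\end{definition}

We now let one player appear on countably many boards. This player sees everything that has happened on all boards and is content with a single victory.

\begin{definition}[Simultaneous strategies]
A \emph{simultaneous strategy} for a player $P\in\{\mathrm I,\mathrm{II}\}$ is a function $\Sigma$ that assigns a word of length at most one to each time $t\in\IN$, board $i\in\IN$ and family of words $(r^j_s)_{j\in\IN,s\leq t}$. A sequence $(r^j)_{j\in\IN}$ of slow runs \emph{follows} $\Sigma$ if
\[r^i_{t+1}=r^i_t\,\Sigma\bigl(t,i,(r^j_s)_{j\in\IN,s\leq t}\bigr)\]
whenever $P$ is to move at $r^i_t$. We call $\Sigma$ \emph{successful} if $P$ wins at least one $r^j$ in every sequence $(r^j)_{j\in\IN}$ that follows $\Sigma$.
\end{definition}

\begin{proposition}[Simultaneous determinacy]
\label{prop:simultaneous}
Assume $\sTD$. If one player has no winning strategy in $G$, then the other player has a successful simultaneous strategy.
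\end{proposition}
\begin{proof}
Suppose that $P$ has no successful simultaneous strategy. We construct a winning strategy in $G$ for the opponent $Q$.

For a finite or infinite sequence $x$ of numbers, let $x-1$ be obtained by deleting the zeros of $x$ and subtracting one from the other entries. The \emph{code} of a point $a\in\Baire$ together with a sequence $(r^j)_j$ of slow runs is $z:=\langle a,b\rangle$, where $b\langle j,s\rangle$ is the number of the word $r^j_s$ in a standard numbering. Since $s\leq\langle j,s\rangle$, the prefix $z|_t$ is determined by $a$ and $(r^j_s)_{j\in\IN,s\leq t}$.

Hence, for each $a\in\Baire$, the following rule defines a simultaneous strategy $\Sigma_a$ for $P$. At time $t$ on board $i$, let $k$ be the number of moves that $P$ has made in $r^i_t$. If the word $h_i(z|_t)-1$ has more than $k$ entries, then $P$ plays its $(k+1)$--st entry. Otherwise $P$ hesitates.

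Let $A$ be the set of all codes of pairs $a,(r^j)_j$ such that $(r^j)_j$ follows $\Sigma_a$ and $Q$ wins every $r^j$. No $\Sigma_a$ is successful, so $A$ is cofinal. By Lemmas~\ref{lem:rich} and~\ref{lem:uniform} there are a continuous $E:\Baire\to A$ and an $e$ with $\Psi_eE=\id$. For $x\in\Baire$ let $r(x)$ be the slow run on board $e$ that is coded in $E(x)$. Then:
\begin{enumerate}
\item For each $t$, the word $r_t(x)$ is a locally constant function of $x$.
\item $Q$ wins $r(x)$.
\item The sequence of moves of $P$ in $\sup_tr_t(x)$ is $x-1$.
\end{enumerate}
Only (3) needs an argument. The words $h_e(E(x)|_t)$ increase to $x$, so the moves of $P$ form a prefix of $x-1$. If there are infinitely many of them, we are done. Otherwise $r(x)$ stabilizes at a word $w$, and by (2) it is $P$ who is to move at $w$. If $x-1$ had a further entry, then this entry would appear in $h_e(E(x)|_t)-1$ for all large $t$, and $P$ would play it. This proves (3).

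By recursion on $m\in\IN^*$ we define words $v_m,w_m,u_m$ with $v_m-1=u_m-1=m$. We start with $v_\varepsilon:=\varepsilon$. Let $v_m$ be given. By (3) the slow run $r(v_m000\dots)$ stabilizes at a word $w_m$ in which the moves of $P$ are $m$. By (2), $P$ is to move at $w_m$. By (1) there is a least $n$ such that
\begin{equation}
\label{eq:occurs}
\text{$w_m$ occurs in $r(x)$ for every $x\in\Baire$ that extends $u_m:=v_m0^n$.}
\tag{$*$}
\end{equation}
For $k\in\IN$, let $v_{mk}$ be $u_m$ followed by the number $k+1$. This completes the recursion.

Since $u_m\prefix v_{mk}$, condition \eqref{eq:occurs} gives $w_m\prefix w_{mk}$. Player $P$ is to move at both words, and has made exactly one more move, namely $k$, in the second. Thus $w_{mk}=w_mkl$ for a single number $l$. The word $w_\varepsilon$ is empty if $P=\mathrm I$, and it consists of one move of $Q$ if $P=\mathrm{II}$. So we obtain a strategy for $Q$ in $G$: open with $w_\varepsilon$ if $Q=\mathrm I$, and answer $l$ in the position $w_mk$.

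If $P$ plays $p\in\Baire$ against this strategy, the resulting run is $\sup_nw_{p|_n}$. Put $x:=\sup_nu_{p|_n}\in\Baire$. By \eqref{eq:occurs} all the words $w_{p|_n}$ occur in $r(x)$. Hence the run equals $\sup_tr_t(x)$, and $Q$ wins it by (2).
\end{proof}

\begin{corollary}
\label{cor:both}
If $\sTD$ holds and $G$ is not determined, then both players have successful simultaneous strategies for $G$.
\end{corollary}

\section{Tournaments}
\label{sec:tournaments}

Two opposing winning strategies cannot exist. Two opposing successful simultaneous strategies are not contradictory in this immediate way, since the players may win on different boards. We show that they yield a fragment of the axiom of choice.

\begin{definition}[Tournament systems]
A \emph{tournament system of size $k\geq1$} is a pair $(V,\sim)$, where $V$ is a linearly ordered set and $\sim$ is an equivalence relation on $V\times\IN$ whose classes have at most $k$ elements. The sets $\{v\}\times\IN$ with $v\in V$ are its \emph{teams}. A \emph{selection} is a set $W\In V\times\IN$ that contains at most one element of each class and infinitely many elements of each team.
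\end{definition}

For $k=2$ one can view the teams as vertices and the two-element classes as edges. Finding a selection is then a form of the sinkless orientation problem, which is closely related to the disjoint complete sections studied in \cite{Mar16}. The splitting of vertices and the iteration in the second and third step below are familiar from distributed degree splitting~\cite{GS17}.

\begin{proposition}[Selection]
\label{prop:selection}
Suppose that both players have successful simultaneous strategies for some game. Let $(V_e,\sim_e)_{e\in\IN}$ be a sequence of tournament systems of sizes $(k_e)_{e\in\IN}$. Then there is a sequence $(W_e)_{e\in\IN}$ such that $W_e$ is a selection for $(V_e,\sim_e)$.
\end{proposition}
\begin{proof}
We fix successful simultaneous strategies $\Sigma_{\mathrm I}$ and $\Sigma_{\mathrm{II}}$. We will define a selection for a system $(V,\sim)$ of size $k$ explicitly from these strategies, the system and $k$. This gives the statement on sequences without any choice. Products with $\IN$ are ordered lexicographically.

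\emph{Step 1.} Let $k=2$. We first construct a set $W$ that contains at most one element of each class and at least one element of each team.

Call a class with two elements a \emph{match}. Its smaller member has the \emph{role} I, and its larger member has the role II. Call $v\in V$ \emph{busy} if every member of the team $\{v\}\times\IN$ belongs to a match. For busy $v$ let $P_v:=\mathrm I$ if infinitely many members of this team have the role I, and let $P_v:=\mathrm{II}$ otherwise. Let $\alpha_{v,0}<\alpha_{v,1}<\dots$ list the members of the team that have the role $P_v$, and let $c(v,j)$ be the match of $\alpha_{v,j}$.

We define slow runs $r^c$ for all matches $c$ at once, by recursion on time. Put $r^c_0:=\varepsilon$. At time $t$, let $\alpha$ be the member of $c$ whose role is to move at $r^c_t$. If $\alpha=\alpha_{v,i}$ for a busy $v$ and some $i$, then $v$ and $i$ are unique, and we put
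\[r^c_{t+1}:=r^c_t\,\Sigma_{P_v}\bigl(t,i,(r^{c(v,j)}_s)_{j\in\IN,s\leq t}\bigr).\]
Otherwise we put $r^c_{t+1}:=r^c_t$. The right-hand sides refer only to times $s\leq t$, so this is a valid recursion.

Let $W$ consist of all elements that belong to no match, together with, for each match $c$, the member whose role wins $r^c$. Then $W$ contains exactly one element of each class. If $v$ is not busy, then $W$ clearly meets the team of $v$. If $v$ is busy, then $(r^{c(v,j)})_{j\in\IN}$ follows $\Sigma_{P_v}$. Hence $P_v$ wins some $r^{c(v,j)}$, and $\alpha_{v,j}\in W$.

\emph{Step 2.} Still for $k=2$, we split each team into infinitely many teams by identifying $(v,\langle i,j\rangle)\in V\times\IN$ with $((v,i),j)\in(V\times\IN)\times\IN$. Step 1, applied to the resulting system, gives a set that meets each of the new teams. This set is a selection for $(V,\sim)$.

\emph{Step 3.} We proceed by recursion on the size. For size $1$ we take $W:=V\times\IN$. Let $(V,\sim)$ have size $k+1$. In each class with at least two elements, match the two least elements, and leave all other elements alone. Step 2 gives a selection $W'$ for this system of size $2$. Each class of $\sim$ has at most $k$ elements in $W'$, and each team has infinitely many. We identify $W'$ with $V\times\IN$ by enumerating the surviving members of each team in increasing order. The restriction of $\sim$ to $W'$ then becomes a system of size $k$. Its selection, regarded as a subset of $W'$, is a selection for $(V,\sim)$.
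\end{proof}

\section{From Pointed Sets to Determinacy}
\label{sec:main}

The last step uses the following two published results. They are the only results on Turing determinacy on which the proof of Theorem~\ref{thm:main} depends.

\begin{fact}[Measurability]
\label{fact:measure}
In $\ZF+\sTD$ the following hold:
\begin{enumerate}
\item Every countable family of non-empty sets of reals has a choice function (Peng and Yu~\cite{PY21}).
\item Every set of reals is Lebesgue measurable (Woodin; see Peng, Wu and Yu~\cite{PWY23}).
\end{enumerate}
\end{fact}

Thus, under $\sTD$, the uniform measure $\mu$ on $\Cantor$ is countably additive, invariant under bitwise addition modulo $2$, and defined on all subsets.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
One direction is Proposition~\ref{prop:Martin}. For the other one, assume $\sTD$ and suppose that some game is not determined. By Corollary~\ref{cor:both} we can use Proposition~\ref{prop:selection}.

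Let $X:=\{\langle a,u\rangle:a\in\Baire,\ u\in\Cantor\}$. For $e\in\IN$ we define an equivalence relation on $X$ by
\[\langle a,u\rangle\approx_e\langle a',u'\rangle:\iff a=a'\text{ and }u(n)=u'(n)\text{ for all }n\geq e+2.\]
Its classes have $2^{e+2}$ elements. We order the set
\[V_e:=\{q\in\Baire:\Phi_q\text{ is total, }\range(\Phi_q)\In X\text{ and }\Psi_e\Phi_q=\id\}\]
lexicographically, and we define
\[J_e:V_e\times\IN\to X,\quad(q,n)\mapsto\Phi_q(nq),\]
where $nq$ is the number $n$ followed by the sequence $q$. The map $J_e$ is injective, since $\Psi_eJ_e(q,n)=nq$. Therefore
\[\alpha\sim_e\beta:\iff J_e(\alpha)\approx_eJ_e(\beta)\]
defines a tournament system $(V_e,\sim_e)$ of size $2^{e+2}$. Let $(W_e)_e$ be a sequence of selections for these systems, and put $B_e:=J_e(W_e)$. Then:
\begin{enumerate}
\item $B_e$ contains at most one element of each class of $\approx_e$.
\item $B_e$ meets $\range(\Phi_q)$ for every $q\in V_e$.
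\end{enumerate}

We claim that $A:=X\setminus\bigcup_eB_e$ is cofinal. Fix $a\in\Baire$ and let $B_{e,a}:=\{u\in\Cantor:\langle a,u\rangle\in B_e\}$. There are $2^{e+2}$ binary sequences that vanish from position $e+2$ on. By (1), the translates of $B_{e,a}$ by these sequences are pairwise disjoint. By Fact~\ref{fact:measure} it follows that $\mu(B_{e,a})\leq2^{-e-2}$, and hence
\[\mu\Bigl(\bigcup_{e\in\IN}B_{e,a}\Bigr)\leq\sum_{e\in\IN}2^{-e-2}=\frac12.\]
So there is a $u\in\Cantor$ with $\langle a,u\rangle\in A$, and this point computes $a$. The claim follows.

By $\sTD$ and Lemmas~\ref{lem:rich} and~\ref{lem:uniform}, there are a continuous $E:\Baire\to A$ and an $e$ with $\Psi_eE=\id$. Let $E=\Phi_q$. Then $q\in V_e$, so by (2) the range of $E$ meets $B_e$. This contradicts $\range(E)\In A$.
\end{proof}

The theorem turns $\AD$ into a pigeonhole principle. We call $B\In\Cantor$ a \emph{pointed Bernstein set} if neither $B$ nor its complement contains a pointed perfect set.

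\begin{theorem}[Pointed Bernstein sets]
\label{thm:Bernstein}
Consider the following statements:
\begin{enumerate}
\item $\AD$.
\item Whenever $\Cantor=\bigcup_{n\in\IN}C_n$, some $C_n$ contains a pointed perfect set.
\item There is no pointed Bernstein set.
\end{enumerate}
In $\ZF$, (1) and (2) are equivalent. In $\ZF+\DC$, all three are equivalent.
\end{theorem}
\begin{proof}
We use Lemma~\ref{lem:rich} throughout.

(1)$\Rightarrow$(2). If no $C_n$ were cofinal, Fact~\ref{fact:measure}~(1) would give points $p_n$ such that no member of $C_n$ computes $p_n$. Then $\iota\langle p_0,p_1,\dots\rangle$ would lie in no $C_n$. So some $C_n$ is cofinal, and $\sTD$ applies.

(2)$\Rightarrow$(1). Let $A\In\Baire$ be cofinal. Let $A_e$ be the set of all $u\in\Cantor$ such that $\Psi_e(u)$ is defined, lies in $A$ and computes $u$. The set $R:=\Cantor\setminus\bigcup_eA_e$ is not rich. Indeed, suppose that $F$ witnesses its richness, and take $p\in A$ that computes a name of $F$. Then $F(p)\equivT p$, and so $F(p)\notin R$. Hence, by (2), some $A_e$ is rich, say via $F$. Then $A$ is rich via $\Psi_eF$. Thus $\sTD$ holds, and Theorem~\ref{thm:main} gives $\AD$.

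(2)$\Rightarrow$(3) is clear.

(3)$\Rightarrow$(2). Suppose that no $C_n$ is rich. Using $\DC$, we choose continuous maps $F_n:\Cantor\to\Cantor$ with $u\leqT F_n(u)$ for all $u$, starting with $F_0:=\id$. Given $F_n$, the set $F_n^{-1}(C_n)$ is not rich, since otherwise composition with $F_n$ would show that $C_n$ is rich. By (3) its complement is rich, say via $H$. We put $F_{n+1}:=F_nH|_{\Cantor}$. The ranges of the $F_n$ form a decreasing sequence of non-empty compact sets, and the range of $F_{n+1}$ misses $C_n$. A point in their intersection lies in no $C_n$, a contradiction.
\end{proof}

\section{The Weakest Discontinuous Problem}
\label{sec:Weihrauch}

We return to the Weihrauch lattice. The \emph{parallelization} $\widehat f$ of a problem $f$ maps $\langle p_0,p_1,\dots\rangle$ to the set of all $\langle q_0,q_1,\dots\rangle$ with $q_i\in f(p_i)$ for all $i$. This operation is monotone for $\leqC$, and $f$ is \emph{parallelizable} if $\widehat f\equivW f$. The \emph{non-computability problem} $\NON$ asks, given $p$, for some $q\not\leqT p$. Brattka~\cite{Bra21} proved that $\NON\equivW\widehat\DIS$.

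We weaken effective discontinuity by dropping the requirement that counterexamples be found uniformly.

\begin{definition}[Pointwise effective discontinuity]
A problem $f$ is \emph{pointwise effectively discontinuous} if there is an $a\in\Baire$ with the following property. For every $q\in\Baire$ there is a $p\in\dom(f)$ with $p\leqT\langle a,q\rangle$ such that $\Phi_q(p)$ is undefined or lies outside $f(p)$.
\end{definition}

Every effectively discontinuous problem has this property, as one can take for $a$ a name of the function $D$.

For $A\In\Baire$ we define the \emph{upper bound problem}
\[\UB_A:\Baire\mto\Baire,\quad p\mapsto\{1z:z\in A\text{ and }p\leqT z\}\cup\{0p'\},\]
where $p'$ is the Turing jump of $p$. The extra solution $0p'$ provides a realizer, so $\UB_A$ is a problem in $\ZF$.

\begin{proposition}[Upper bound problems]
\label{prop:UB}
Let $A\In\Baire$.
\begin{enumerate}
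\item $\UB_A$ is total and parallelizable.
\item $\UB_A$ is continuous if and only if $A$ is rich.
\item If $A$ is cofinal, then $\UB_A$ is not pointwise effectively discontinuous.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Given $p=\langle p_0,p_1,\dots\rangle$, apply $\UB_A$ to $p$. An answer $1z$ is a solution for every $p_i$. From the answer $0p'$ we can compute all $0p_i'$ uniformly.

(2) If $F$ witnesses richness, then $p\mapsto1F(p)$ is a continuous realizer. Conversely, let $\Phi_q$ be a realizer. The set of all $p$ for which $\Phi_q(p)$ begins with $0$ is open. If it were non-empty, it would contain a point $p=wq$ with $w\in\IN^*$, and this would give $p'\leqT p$. So $\Phi_q(p)=1F(p)$ for all $p$, and $F$ witnesses richness.

(3) Given $a$, take $z\in A$ with $a\leqT z$, and take a name $q\leqT z$ of the constant function with value $1z$. Every $p\leqT\langle a,q\rangle$ is computable from $z$, so $\Phi_q(p)\in\UB_A(p)$.
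\end{proof}

By Theorem~\ref{thm:main} and Lemma~\ref{lem:rich}, any failure of $\AD$ produces a cofinal set that is not rich. Hence the kind of counterexample that is built in \cite{Bra23} from a well-ordering of the reals already exists as soon as a single game is not determined.

\begin{corollary}
\label{cor:counterexample}
In $\ZF$, if $\AD$ fails, then there is a total parallelizable problem that is discontinuous but not even pointwise effectively discontinuous.
\end{corollary}

\begin{theorem}[Weihrauch determinacy]
\label{thm:Weihrauch}
In $\ZF+\DC$ the following are equivalent:
\begin{enumerate}
\item $\AD$.
\item $\DIS\leqC f$ for every discontinuous problem $f$.
\item $\NON\leqC f$ for every discontinuous parallelizable problem $f$.
\item Every discontinuous total parallelizable problem is pointwise effectively discontinuous.
\item There is a discontinuous problem $f$ with Borel domain such that $f\leqC g$ for every discontinuous problem $g$.
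\end{enumerate}
\end{theorem}
\begin{proof}
(1)$\Rightarrow$(2) is Theorem~\ref{thm:Brattka}. If (2) holds and $f$ is discontinuous and parallelizable, then $\NON\equivW\widehat\DIS\leqC\widehat f\equivW f$, which gives (3). Since $\DIS\leqW\NON$, Theorem~\ref{thm:Brattka}~(1) shows that (3) implies (4). The implication (4)$\Rightarrow$(1) is Corollary~\ref{cor:counterexample}. As $\DIS$ is total and discontinuous, (2) implies (5).

It remains to prove (5)$\Rightarrow$(1). Let $f$ be as in (5), and let $A$ be cofinal. The restriction $\NON|_A$ is realized by the Turing jump. It is discontinuous, because $\Phi_q$ fails on every member of $A$ that computes $q$. So $f\leqC\NON|_A$ via continuous $H,K$. A realizer can be restricted to $A$ and changed at any one point. Hence $K$ maps $\dom(f)$ into $A$, and $H\langle p,y\rangle\in f(p)$ for all $p\in\dom(f)$ and $y\not\leqT K(p)$. It follows that the problem $g:=\NON\circ K|_{\dom(f)}$ is discontinuous.

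The domain and the graph of $g$ are Borel. It is shown in \cite[Section~4]{Bra23} that Borel determinacy for games on $\IN$ makes every such discontinuous problem effectively discontinuous.\footnote{Borel determinacy~\cite{Mar75} is available in $\ZF+\DC$. A Borel payoff set has a code $c$, the game is determined in $L[c]$, and being a winning strategy is $\Pi^1_1(c)$ and therefore absolute.} Let $D$ witness this for $g$. Let $S$ be a computable function such that $\Phi_{S(p)}$ is the constant function with value $p$. Then $p\notin gDS(p)$, which means $p\leqT KDS(p)$. Thus $KDS$ witnesses that $A$ is rich. So $\sTD$ holds, and $\AD$ follows from Theorem~\ref{thm:main}.
\end{proof}

Statement (2) is Weihrauch determinacy, so this answers Question~\ref{quest:Brattka}. Two further questions in \cite{Bra23} also receive positive answers: Weihrauch determinacy implies that all sets have the Baire property, and it implies $\AD$ in the presence of that property.

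\section{Conclusions}
\label{sec:conclusions}

Martin's theorem on pointed perfect trees has turned out to be an equivalent form of the axiom of determinacy. The same is true, over $\ZF+\DC$, of the statement that $\DIS$ is the weakest discontinuous problem, and of the statement that $\NON$ is the weakest discontinuous parallelizable problem.

Our proof does not show that $\TD$ implies $\AD$. It uses a continuous map into a cofinal set twice, whereas $\TD$ only provides a member of the set in each degree of a cone. By Theorem~\ref{thm:Bernstein}, the conjectured equivalence of $\TD$ and $\AD$ over $\ZF+\DC$ now amounts to a positive answer to the following question.

\begin{question}
In $\ZF+\DC$, does the existence of a pointed Bernstein set imply that the Turing degrees can be split into two cofinal sets?
\end{question}

We have also not decided whether the restriction to Borel domains can be removed from Theorem~\ref{thm:Weihrauch}~(5), nor whether Wadge determinacy for sets implies $\AD$. In both cases it would now suffice to rule out pointed Bernstein sets.

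\end{document}
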